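\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,booktabs}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\Oh}{\widehat{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\title{Write-Efficient Edit Distance in Almost Quadratic Time\\ and Cube-Root Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(M,\omega)$-ARAM has a small memory of $M$ words and a large memory in
which a read costs $1$ and a write costs $\omega$. Blelloch, Fineman, Gibbons,
Gu and Shun showed that the edit distance of strings of lengths $m$ and $n$,
and the length of their longest common subsequence, can be found in this model
at cost $O(\omega mn/(M\min(\omega^{1/3},M^{1/2})))$. Their algorithm saves
writes by making polynomially more reads.

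We give a deterministic algorithm that, up to a factor $M^{o(1)}$, makes $mn$
operations, $mn/M$ reads and only $mn/M^3$ writes. Its cost is thus
$(mn/M+\omega mn/M^3)M^{o(1)}$. For all $\omega\le M^2$ this is optimal, up to
the factor $M^{o(1)}$, among algorithms that test characters for equality. On
an ordinary RAM the algorithm solves both problems exactly in $n^{2+o(1)}$ time
and $n^{1/3+o(1)}$ space. The main new tool is a way to recompute a long curve
that separates two nearby shortest paths from a constant number of stored
values.
\end{abstract}

\section{Introduction}

The dynamic programs for edit distance (ED) and longest common subsequence
(LCS) fill a table of $mn$ entries in order to return one number. With a cache
of $M$ words, the usual tiling reads $\Theta(mn/M)$ words of main memory and
writes just as many. How many of these writes are needed? Must every saving in
writes be paid for with more reads?

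Blelloch, Fineman, Gibbons, Gu and Shun~\cite{BFGGS} introduced the
$(M,\omega)$-Asymmetric RAM (ARAM) to study such questions for memories with
expensive writes. They proved that the tiling is optimal if the table is
evaluated as a DAG of opaque values. They then went below this bound with a
\emph{path sketch}, which uses the fact that shortest paths do not cross. For
$k\le\sqrt M$, it divides the writes by $k$ and multiplies the reads and
operations by $k^2$.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.35}
\caption{Bounds for ED and LCS on the $(M,\omega)$-ARAM ($^\dag$main result).}
\label{tbl}
\begin{tabular}{lcc}
\toprule
 & {\bf ARAM cost $Q$} & {\bf time $T$}\\
\midrule
tiling & $O(\omega mn/M)$ & $O(mn+\omega mn/M)$\\
path sketch~\cite{BFGGS} & $O(\omega mn/\min(\omega^{1/3}M,M^{3/2}))$
 & $O(mn+\omega mn/\min(\omega^{1/3}M^{2/3},M^{3/2}))$\\
Theorem~\ref{thm:main}$^\dag$ & $(mn/M+\omega mn/M^3)\,M^{o(1)}$
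 & $(mn+\omega mn/M^3)\,M^{o(1)}$\\
\midrule
lower bound (Theorem~\ref{thm:lower}) & $\Omega(mn/M)$ & $\Omega(mn)$\\
\bottomrule
\end{tabular}
\end{table}

We divide the writes by $M^{2-o(1)}$ and multiply the reads and operations by
only $M^{o(1)}$; see Table~\ref{tbl}. Up to the factor $M^{o(1)}$, the cost is
what it would be with free writes whenever $\omega\le M^2$, and the same holds
for the time whenever $\omega\le M^3$. The improvement in cost
over~\cite{BFGGS} is polynomial in $M$ as soon as $\omega\ge M^{\varepsilon}$,
and it reaches $M^{3/2-o(1)}$ at $\omega=M^2$.

The result rests on an algorithm that handles a tile of side $M^{3-o(1)}$
with no intermediate writes. One cannot do this by storing a sketch of a path
at resolution $M$, because a single such sketch has about $M^2$ entries. We
instead store a few values from which a curve separating two paths can be
recomputed. As a corollary, ED and LCS can be computed on an ordinary RAM in
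almost quadratic time and $n^{1/3+o(1)}$ space.

\myparagraph{Related Work}
We know of no earlier improvement on the ARAM bounds of~\cite{BFGGS} for these
problems. Blelloch and Gu~\cite{BG} give write-efficient algorithms for dynamic
programs with non-local dependencies, a class that excludes ED.

For space, Hirschberg~\cite{Hir} finds an optimal alignment in quadratic time
and linear space. Kiyomi, Horiyama and Otachi~\cite{KHO} compute ED and LCS in
$O(n^3)$ time and $n/2^{\Omega(\sqrt{\log n})}$ space, and Chmel et
al.~\cite{CDKMR} obtain a polynomial-time catalytic analogue. The path
sketch, run on one tile with $M=n^{3/4}$, already gives $O(n^{5/2})$ time and
$O(n^{3/4})$ words \cite[Appendix~A]{BFGGS}. Reachability in layered planar
graphs can be decided in $O(n^\varepsilon)$ space and polynomial time~\cite{CT}.

Several of our ingredients are known. Recomputing distances inside regions
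delimited by shortest paths is the idea of the path sketch.
Lemma~\ref{lem:trace} combines Hirschberg's middle-row recursion with the
median recursion for noncrossing paths and monotone
matrices~\cite{FKU,SMAWK}. The curves that we recompute approximate bisectors
of two additively weighted sources, which have been used for planar
graphs~\cite{Cab} and for edit distance oracles~\cite{CGMW}. The proofs below
are self-contained.

\section{Model and Preliminaries}
\label{sec:prelim}

The $(M,\omega)$-ARAM has a \emph{small-memory} of $M$ words and an unbounded
\emph{large-memory}. Words have $\Theta(\log n)$ bits. If an algorithm makes $R$
reads and $X$ writes in large-memory, its \emph{ARAM cost} is $Q=R+\omega X$. Its
\emph{time} $T$ also counts the operations in small-memory. The strings start
in large-memory and have lengths $n\ge m\ge M$. The answer may be left in
small-memory.

We use an integer parameter $s\le n$, larger than a suitable constant. Put
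\[
\delta=(\log\log s/\log s)^{1/3},
\]
and write $\Oh(x)$ for $x\cdot s^{O(\delta)}$. This notation absorbs powers of
$\log s$. One \emph{unit} of work consists of $s^2$ operations in small-memory
and $s$ reads from large-memory.

\myparagraph{Layered graphs}
In a \emph{layered graph}, the vertices of each layer have consecutive integer
\emph{positions}. Every edge goes from one layer to the next and changes the
position by at most one, and no two edges cross. Every vertex outside the first
layer has an in-edge, and every vertex outside the last has an out-edge.
Positions and edge weights are integers of $O(\log n)$ bits. The \emph{height} is
the number of layers minus one, and the \emph{width} is the size of the largest
layer.

The graph is given implicitly. The ends of a layer and the edges at a vertex
can be computed in $O(1)$ operations. For any window of height $s$ and width
$3s$, there are $O(s)$ words of large-memory such that, once they are read,
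each weight in the window can be computed in $O(1)$ operations. Reversing all
edges gives another layered graph.

The alignment grid has nodes $(i,j)$ with $0\le i\le m$ and $0\le j\le n$, joined
by horizontal, vertical and diagonal edges. For ED, a diagonal edge whose
characters match has weight $0$ and all other edges have weight $1$. For LCS
these weights are $-1$ and $0$. Up to sign, the answer is the distance from
$(0,0)$ to $(m,n)$. Subdivide each diagonal edge at its midpoint, giving its
weight to the first half, and put $(i,j)$ on layer $i+j$ at position $j-i$. The
result is a layered graph of width at most $2m+1$, since a window involves only
$O(s)$ characters.

\myparagraph{Unique shortest paths}
We regard a path as a function from layers to positions. Two paths that change
their left-to-right order share a vertex. Hence the pointwise minimum and
maximum of two paths are paths, and together they use the same edges as the
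original two.

Once and for all, multiply the weights by a large $N=n^{O(1)}$ and add to each
edge the position of its head. The original distances are recovered by
rounding. If $P$ and $P'$ are shortest paths with the same ends, then so are
their minimum and maximum. Since $N$ is large, these two have the same sum of
positions, which forces $P=P'$. Thus shortest paths are unique, and they remain
unique when vertices are deleted.

\section{Lower Bound}

We first record the benchmark for our algorithm. It is the adversary argument
of~\cite{AHU,WC}, followed by a count of reads.

\begin{theorem}
\label{thm:lower}
A deterministic algorithm for ED or LCS over an unbounded alphabet that treats
characters as atomic words, and inspects them only by equality tests in
small-memory, has $Q=\Omega(mn/M)$ and $T=\Omega(mn)$.
\end{theorem}

\begin{proof}
Run the algorithm on $m+n$ distinct characters. For LCS it must test every pair
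$(i,j)$, since making an untested pair equal changes the answer.

For ED the answer is $n$. Take a diagonal $j-i=d$ with $-m/4\le d\le n-m$, and
let $e=\max(0,-d)$. The diagonal has $m-e$ pairs, and aligning along it costs
$n+e$ minus the number of matches. If more than $e$ of its pairs were untested,
we could make each of them a match and change the answer without changing any
test. So at least $m-2e\ge m/2$ pairs are tested on each of at least $n/4$
diagonals.

In both cases at least $mn/8$ pairs meet in small-memory, and each read creates
at most $M$ such pairs.
\end{proof}

\section{Shortest Paths without Writes}

\begin{theorem}
\label{thm:tile}
Let $s\le H,W\le 5s^3$. Consider a layered graph of height at most $H$ and width
at most $W$ whose first layer is a single vertex. The distances from this
vertex to the last layer can be listed from left to right in $\Oh(HW/s^2)$
units, using $\Oh(s)$ words of small-memory and no writes to large-memory.
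\end{theorem}

\myparagraph{Overview}
The algorithm divides the graph along shortest paths into narrow regions and
handles them one at a time. If the boundary of a region is recorded every $s$
layers, the height is limited to about $s^2$. To go further, we begin a region
only where the shortest paths into it have split into more than $s$ branches.
Just above that point there are few branches, and their values can be stored.
Below it, two of the branches must be close together. A curve between these two
can be recomputed for $s^2$ layers from $O(1)$ numbers, and we use such curves
as boundaries. The same recursion is applied twice, first with stored
boundaries and then with recomputed ones.

For a sufficiently large $L=\Theta(\log^5 s)$, the parameters are
\[
b=\lceil(4L)^{1/\delta}\rceil,\qquad c=\lceil(4bL)^{1/\delta}\rceil,\qquad
\gamma=26,\qquad p=4\gamma c,\qquad q=4ps.
\]
Since $\log c=O(\delta^{-2}\log\log s)=O(\delta\log s)$, we have
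$b,c,p=\Oh(1)$ and $q=\Oh(s)$. In particular $q\le s^2$.

\myparagraph{Corridors}
A \emph{corridor} $C$ consists of layers spaced $\beta s$ apart, called
\emph{rows} $0,\dots,h$, and an interval $I_r$ on each row $r$, called its
\emph{gate}. It is \emph{fine} if $\beta=1$ and \emph{coarse} if $\beta=s$. A
path in $C$ must meet each row inside its gate and is unrestricted between
rows. \emph{Slab} $r$ is the portion between rows $r-1$ and $r$. Each slab has a
\emph{size} of at least $1$, which is stored with it, and $|C|$ is the sum of
these sizes. The size of fine slab $r$ is $1+(|I_{r-1}|+|I_r|)/s$.

A coarse slab has $s+1$ \emph{fine rows} $0,\dots,s$, spaced $s$ layers apart.
It comes with a left \emph{wall} $\lambda$ and a right wall $\lambda'$, each of
which assigns a position to every fine row. We require that, on the fine rows,
the two gates and every shortest path from one gate to the other lie between
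the walls. The walls therefore have no effect on distances. Each wall has an
integer \emph{price} $t\ge1$, and its positions can be computed from its
description in $\Oh(st)$ units and $\Oh(s)$ words. We use three kinds of wall:
an explicit list, a side of the whole graph (both of price $1$), and a shifted
copy of the curve in Lemma~\ref{lem:fence}. If the walls have prices $t$ and
$t'$, the size of the slab is
\[
t+t'+\frac1{s^2}\sum_{r=0}^{s}\bigl(\lambda'(r)-\lambda(r)+1\bigr).
\]
All our corridors have at most $ps$ slabs, size at most $s^5$, and a description
of $\Oh(s)$ words.

\myparagraph{Sweeps}
A \emph{sweep} of $C$ receives at most $q$ \emph{sources} $u\in I_0$ with values
$f(u)$. Let
\[
D(v)=\min_u\,\bigl(f(u)+d(u,v)\bigr),
\]
where $d$ is the distance in $C$. A path attaining this minimum is
\emph{optimal}. Its vertices are the \emph{ancestors} of $v$, and its source is
the \emph{root} of $v$. The sweep lists the values and roots of the vertices of
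$I_h$ from left to right, with value $\infty$ for unreachable vertices. It can
be paused between outputs. A backward sweep is a sweep in the reversed graph.

Each sweep first appends the rank of every source to its value, as $O(\log s)$
further fractional bits. These bits identify the root and are removed from the
output. Within the sweep, every reachable vertex then has a unique optimal
path. Two optimal paths that share a vertex agree up to that vertex, so optimal
paths keep their left-to-right order. Sweeps will be nested to depth
$O(\log s)$, so every number fits in $O(\log s)$ words.

\myparagraph{Finding ancestors}
Sweeps can be used to recover many optimal paths at once.

\begin{lemma}
\label{lem:trace}
Let $Y$ be a set of at most $q$ vertices in the last gate of $C$, each with a
unique optimal path.
\begin{enumerate}
\item[(a)] Suppose that there are arbitrarily many sources, whose values $f$
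can be listed from left to right. The values and roots of $Y$, and the values
of these roots, can be found with $O(\log s)$ listings of $f$ and $O(\log s)$
sweeps of $C$.
\item[(b)] Suppose that there are at most $q$ sources. The ancestors of $Y$ and
their values can be listed row by row, starting at row $0$, using sweeps on
ranges of slabs of $C$ whose sizes sum to $O(|C|\log^2s)$.
\end{enumerate}
Both procedures store $\Oh(s)$ words and run at most two sweeps or listings at
a time.
\end{lemma}

\begin{proof}
(a) We solve the vertices of $Y$ in rounds. Let $U$ be the set of roots found so
far, and let $Y'$ contain the median of each maximal run of unsolved vertices.
Sweep from $U$, with values $f$, to get an upper bound $z(y)\ge D(y)$ for each
$y\in Y'$. Replace $\infty$ by a number larger than all finite values. A
backward sweep from $Y'$ with values $-z$ then lists
\[
g(u)=\min_{y\in Y'}\,\bigl(d(u,y)-z(y)\bigr),\qquad u\in I_0.
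\]

Fix $y\in Y'$. Let $y^-<y<y^+$ be the nearest solved vertices, with roots
$u^-$ and $u^+$; a missing root is taken to be $\pm\infty$. The root of $y$ lies
in $[u^-,u^+]$. Consider a source $u$ with $u^-<u<u^+$ and a vertex $y'\in Y'$
with $y'>y$. Any path from $u$ to $y'$ meets the optimal path from $u^+$ to
$y^+$. Replacing its prefix by the prefix of that path shows that
$z(y')\le f(u)+d(u,y')$. The same holds for $y'<y$. So if $f(u)+g(u)<0$, the
minimum defining $g(u)$ is attained at $y$.

If the root of $y$ is strictly between $u^-$ and $u^+$, it is not in $U$, and
uniqueness gives $z(y)>D(y)$. The minimum of $f+g$ on this open interval is
then $D(y)-z(y)<0$, and it is attained only at the root. Otherwise $z(y)=D(y)$,
the function $f+g$ is nonnegative on the interval, and the forward sweep has
already reported the root. The open intervals of different medians are
disjoint. Hence one simultaneous listing of $f$ and $g$ solves all of $Y'$.
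There are $O(\log q)$ rounds.

(b) One sweep gives the answer on the first and last rows. If there are other
rows, apply (a) to the lower half of $C$, listing the values on the middle row
by sweeping the upper half. This gives the ancestors on the middle row. Recurse
on the upper half with these ancestors as targets, and then on the lower half
with them as sources. The optimal paths remain unique in both halves. Each of
the $O(\log s)$ levels uses sweeps of total size $O(|C|\log s)$.
\end{proof}

\myparagraph{Two properties}
The recursion uses only the following facts about a kind of corridor. The first
is its base case, and the second cuts a slab into narrower slabs.

\begin{description}
\item[(B)] A corridor $C$ with at most $p$ slabs can be swept in
$\Oh(\beta|C|)$ units and $\Oh(s)$ words.
\item[(C)] Suppose that at most $q$ optimal paths of a sweep cross a slab of
size $\mu$, and that their entry and exit vertices are given with their values.
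The paths are divided from left to right into at most $p$ groups. Each group is
labelled \emph{thick} or \emph{new}, and each thick group has more than $s$
distinct entry vertices. Then, in $\Oh(\beta\mu)$ units and $\Oh(s)$ words, we
can build for every group a slab whose gates are the intervals spanned by its
entry vertices and by its exit vertices. If $\nu$ groups are new, these slabs
have total size at most $\gamma(\mu+\nu)$. The description of a thick group's
slab exceeds that of the original slab by $\Oh(1)$ words, and that of a new
group's slab has $\Oh(s)$ words.
\end{description}

\begin{lemma}
\label{lem:fine}
Fine corridors satisfy (B) and (C).
\end{lemma}

\begin{proof}
For (B), run the slabs as a pipeline. The values of $s$ consecutive vertices of
$I_r$ depend on at most $3s$ consecutive values on $I_{r-1}$. Ordinary dynamic
programming on one window computes them in $\Oh(1)$ units. Each slab keeps a
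buffer of $O(s)$ values and asks the preceding slab for more as its window moves
right. Slab $r$ processes at most $1+|I_r|/s$ windows.

For (C), the gates of consecutive groups share at most one vertex. So the total
size is at most $\mu$ plus twice the number of groups. There are at most $\mu$
thick groups, because each has more than $s$ entry vertices. The total is thus
at most $3\mu+2\nu$.
\end{proof}

\myparagraph{Covers}
We now describe a sweep of a corridor $C$ of either kind, assuming (B) and (C).
Let $A=|C|$. If $C$ has at most $p$ slabs, we use (B). Otherwise $A>p$. Greedily
divide the slabs into $O(b)$ consecutive \emph{pieces}, each of which is a single
slab or has size at most $A/b$. Subdivide these into $O(c)$ \emph{parts} in all,
each of which is a single slab or has size at most $A/c$. The rows bounding the
parts are \emph{marked}.

A \emph{cover} of row $r$ divides its reachable vertices into $O(p\log s)$
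sets $J$, each consecutive among the reachable vertices. For each $J$ it holds a
\emph{bundle}, which consists of:
\begin{itemize}
\item a corridor from some row $\rho_J$ to row $r$ whose gates are spanned by the
ancestors of $J$;
\item at most $q$ sources on row $\rho_J$, with their values $D$, that include all
ancestors of $J$ on that row;
\item the ancestors of these sources, with values, on the marked rows up to
$\rho_J$.
\end{itemize}
Each bundle must have size at most $A/c$, and their total size must be
$O(A\log s)$. We allow $\rho_J=r$, in which case the bundle is a table of values.

The gates of a bundle lie inside those of $C$ and contain the optimal paths to
$J$. So sweeping the bundle gives the values $D$ on $J$, and the optimal paths to
$J$ in the bundle are exactly the suffixes of those in $C$. Sweeping the bundles
in order lists $D$ on the whole row.

The sources of $C$ form a cover of row $0$. We build a cover of the last row of
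each piece in turn, keeping only the previous cover, and the final cover gives
the output. All sweeps made along the way are recursive calls.

The reachable vertices are found without reading any weights. The vertices
reachable from one source form an interval on each layer. Following the ends of
these intervals for all sources takes $O(qh\beta s)$ operations, which is
$\Oh(\beta A)$ units.

\myparagraph{Building a cover}
Suppose that the current piece runs from row $r'$ to row $r$, and that row $r'$
is covered. A \emph{probe} takes at most $q$ reachable vertices of row $r$ and
lists their ancestors, with values, on rows $0,\dots,r$ in order. It has three
steps.
\begin{enumerate}
\item Find the ancestors on row $r'$ by Lemma~\ref{lem:trace}(a) on the current
piece, using the cover to list the values on row $r'$.
\item Follow these ancestors through their bundles by Lemma~\ref{lem:trace}(b).
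Together with the data stored for the bundles' sources, this gives the ancestors
on all marked rows up to $r'$.
\item Apply Lemma~\ref{lem:trace}(b) to each part above $r'$ in order, and then to
the current piece. In each case the known ancestors are the sources and targets.
\end{enumerate}
If the current piece has size $A'$, a probe makes sweeps of total size
$O(A'\log^2s)$ inside that piece. It makes sweeps of total size $O(A\log^3s)$
inside bundles and parts. Because of the marked rows, it never has to sweep an
earlier piece as a whole.

The new cover is built in rounds. Each round starts with at most $p$ disjoint
\emph{pending} sets $J$. Initially there is one, containing all reachable
vertices of row $r$. One probe turns all pending sets with at most $s$ vertices
into tables. The other pending sets are handled together as follows.

The \emph{split row} of two vertices is the first row on which their ancestors
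differ. Their ancestors also differ on every later row. A \emph{gap} of $J$ is a
pair of consecutive vertices of $J$. Order the gaps by split row, breaking ties
from left to right. We first find the $s$ earliest gaps of each $J$.

To do so, keep at most $s$ disjoint ranges of gaps, starting with the range of
all gaps. Halve every range that has more than one gap. Since optimal paths are
ordered, the least split row in a range is the split row of its two end
vertices. One probe, on at most $4sp=q$ vertices, finds these rows for all
ranges of all sets. For each $J$, keep the $s$ ranges whose earliest gaps come
first. None of the $s$ earliest gaps is ever discarded, so they are found after
$O(\log s)$ probes.

Let $Y_J$ consist of the vertices of these $s$ gaps and the two ends of $J$. Let
$\sigma_J$ be the largest split row of the $s$ gaps. Then:
\begin{enumerate}
\item[(i)] $Y_J$ has more than $s$ distinct ancestors on every row from
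$\sigma_J$ to $r$.
\item[(ii)] If $\sigma_J\ge1$, then $J$ and $Y_J$ have the same ancestors on row
$\sigma_J-1$, because no other gap has split by that row.
\end{enumerate}
Set $\rho_J=\max(\sigma_J-1,0)$. The sources for $J$ are the ancestors in (ii), or,
if $\sigma_J=0$, the sources of $C$ between the roots of the ends of $J$.

Now probe the union of the sets $Y_J$, and apply (C) to each slab as it is
listed. In slab $j$, the paths to $Y_J$ form a thick group if $j>\sigma_J$, form a
new group if $j=\sigma_J$, and are omitted if $j<\sigma_J$. The thick labels are
valid by (i). The same probe supplies the sources and their ancestors on the
marked rows. This produces a bundle for every pending set. We accept those of
size at most $A/c$. Each other set is halved, and its halves are pending in the
next round.

\begin{lemma}
\label{lem:cover}
This procedure builds a cover of row $r$ with $O(\log^2s)$ probes.
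\end{lemma}

\begin{proof}
Each pending set is new in at most one slab. By (C), the bundles of one round
have total size at most $\gamma(A+p)\le2\gamma A$. So at most $2\gamma c$ of them
are rejected, and the next round has at most $4\gamma c=p$ pending sets. A gate
has at most $s^2A\le s^7$ vertices, so there are $O(\log s)$ rounds. The accepted
bundles therefore number $O(p\log s)$ and have total size $O(A\log s)$.
\end{proof}

\begin{lemma}
\label{lem:sweep}
If corridors of one kind satisfy (B) and (C), then any corridor $C$ of that kind
can be swept in $\Oh(\beta|C|)$ units and $\Oh(s)$ words.
\end{lemma}

\begin{proof}
Consider a call of size $A$. It makes $O(b\log^2s)=\Oh(1)$ probes. Its
bookkeeping, its uses of (C), and its sweeps of single slabs by (B) cost
$\Oh(\beta A)$ units in all. The cost of consuming a listing is charged to the
sweep that produces it.

The remaining recursive calls are of two types. Calls inside a current piece
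have size at most $A/b$. Each piece is current only once, so their total size is
$O(A\log^4s)\le LA$. Calls inside bundles and parts have size at most $A/c$, and
their total size is $O(bA\log^5s)\le bLA$. By induction, the sizes of all calls
in the recursion sum to at most $2A^{1+\delta}$, since
\[
A+2LA\,(A/b)^\delta+2bLA\,(A/c)^\delta
\;\le\;A+\tfrac12A^{1+\delta}+\tfrac12A^{1+\delta}\;\le\;2A^{1+\delta}.
\]
As $A^\delta\le s^{5\delta}$, the total cost is $\Oh(\beta A)$ units.

The recursion has depth $O(\log_bs)=O(\delta\log s)$. A bundle has at most $ps$
slabs, of which at most one is new. By (C), descriptions thus grow by $\Oh(s)$
words per level and always take $\Oh(s)$ words. A call holds $\Oh(1)$ bundles and
so uses $\Oh(s)$ words. It has at most two active children, so at most
$2^{O(\delta\log s)}=\Oh(1)$ calls are active at any time.
\end{proof}

By Lemmas~\ref{lem:fine} and~\ref{lem:sweep}, a fine corridor $C$ can be swept in
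$\Oh(|C|)$ units. We use this to prove (B) and (C) for coarse corridors.

\myparagraph{Recomputing a boundary}
Let $P<P'$ be two optimal paths of a coarse sweep that are disjoint within some
slab. Write $P(r)$ for the position of $P$ on fine row $r$ of this slab, and put
\[
a(P,P')=\sum_{r=0}^s\bigl(P'(r)-P(r)\bigr).
\]
We follow the point at which the better of their two entry vertices changes,
keeping only the values near that point. This works if we stop only at rows
where the paths are close.

\begin{lemma}
\label{lem:fence}
Let $t=\lceil a(P,P')/s\rceil$. There is a sequence $\phi(0),\dots,\phi(s)$ with
\[
P(r)-ts\;\le\;\phi(r)\;\le\;P'(r)+ts\qquad(0\le r\le s)
\]
that can be computed from $O(1)$ stored numbers in $\Oh(st)$ units and $\Oh(s)$
words, without access to the corridor.
\end{lemma}

\begin{proof}
A path moves by at most $s$ between consecutive fine rows. If $t\ge s$, the
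constant sequence $P(0)$ therefore suffices. Suppose that $t<s$. On some residue
class modulo $t$ of the rows $1,\dots,s$, the differences $P'(r)-P(r)$ sum to at
most $a(P,P')/t\le s$. Let $r_1<r_2<\cdots$ be the rows of this class, and let
$r_0=0$. Then
\begin{equation}
\label{eq:close}
P'(r_k)-P(r_k)\le s\quad\text{for }k\ge1,\qquad P'(0)-P(0)\le s+2ts.
\end{equation}
We store $t$, $r_1$, the direction of the sweep, and the entry vertices $u,u'$ of
$P,P'$ with their values $D(u),D(u')$.

Paths are unrestricted inside a coarse slab. Hence, for each vertex $v$ of $P$
or $P'$ in the slab, that path is the unique best way to reach $v$ from the two
weighted sources $u,u'$ \emph{in the whole graph}.

On row $r_k$ we keep a set $B_k$ of at most $2s+1$ vertices, each with a value and
a color. We maintain three invariants.
\begin{enumerate}
\item The value of a red vertex is $D(u)$ plus the length of some path from $u$
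to it. The same holds for blue vertices and $u'$.
\item All red vertices are to the left of all blue vertices.
\item $B_k$ contains $P(r_k)$ in red and $P'(r_k)$ in blue, both with their values
$D$.
\end{enumerate}
Start with $B_0=\{u,u'\}$ and $z_0=P(0)$. Given $B_k$, sweep from it to row
$r_{k+1}$ in a fine corridor whose gates extend $ts$ beyond both ends of $B_k$.
These gates exclude no path from $B_k$. Give each reachable vertex the color of
its root.

The first invariant clearly holds for these vertices, and the second holds
because roots are ordered. The value at $P(r_{k+1})$ is at most its value $D$,
since the sweep can follow $P$. By the first invariant and uniqueness, it equals
$D$ and the vertex is red. In the same way, $P'(r_{k+1})$ is blue and has its value
$D$. So the position $z_{k+1}$ of the last red vertex satisfies
\[
P(r_{k+1})\le z_{k+1}<P'(r_{k+1}).
\]
Repeat the sweep, and let $B_{k+1}$ consist of the reachable vertices within $s$
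of $z_{k+1}$. By~\eqref{eq:close}, the third invariant holds.

Set $\phi(r)=z_k$, where $k$ is the largest index with $r_k\le r$. Since
$r-r_k\le t$, the required inequalities follow. By~\eqref{eq:close}, each fine
corridor used has at most $t$ slabs and gates of width $O(ts)$, so its size is
$O(t^2)$. There are $O(s/t)$ of them, and the total cost is $\Oh(st)$ units.
\end{proof}

\begin{lemma}
\label{lem:coarse}
Coarse corridors satisfy (B) and (C).
\end{lemma}

\begin{proof}
Given a coarse corridor $C$ with at most $p$ slabs, compute its walls. Keep its
gates, and use the intervals between the walls as gates on the other fine rows.
This gives a fine corridor with at most $ps$ slabs and size at most $3s|C|$.
Shortest paths between the original gates are unchanged. Computing the walls
and sweeping the fine corridor take $\Oh(s|C|)$ units, which proves (B).

For (C), convert the slab to a fine corridor in this way. Use the entry vertices
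as sources and the exit vertices as targets. Lemma~\ref{lem:trace}(b) then lists
the given paths on all fine rows in $\Oh(s\mu)$ units. For a group $g$, let $a_g$
be the value of $a(\cdot,\cdot)$ for its leftmost and rightmost paths. The groups
are ordered and lie between the old walls, so $\sum_g a_g\le s^2\mu$.

Within the slab, the two extreme paths of $g$ are shortest paths in the whole
graph. A shortest path between the gates of $g$ stays between them, since
otherwise it would leave one of them and return to it, contradicting uniqueness.
Any walls that enclose the two extreme paths are therefore valid for $g$.

For a new group, store the extreme paths as explicit walls. Its slab has size at
most $3+a_g/s^2$. The new groups contribute at most $\mu+3\nu$ in all.

In a thick group $g$, choose $s+1$ paths with distinct entry vertices. They are
disjoint in the slab. Some consecutive two of them, $P_g<P_g'$, satisfy
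$a(P_g,P_g')\le a_g/s$, and we find such a pair by keeping $s$ sums during the
listing. A second listing finds the residue class needed in
Lemma~\ref{lem:fence}. Let $\phi_g$ and $t_g$ be given by that lemma. Disjointness
gives $a(P_g,P_g')>s$, so
\begin{equation}
\label{eq:price}
t_g\le 2a_g/s^2,\qquad\text{and hence}\qquad \tau:=\sum_{g\text{ thick}}t_g\le2\mu.
\end{equation}

Number the thick groups consecutively from left to right. Group $g$ takes its
walls from its neighbors: its left wall is $\phi_{g-1}-t_{g-1}s$, of price
$t_{g-1}$, and its right wall is $\phi_{g+1}+t_{g+1}s$, of price $t_{g+1}$. Where a
neighbor is missing, it takes the old wall. These walls enclose the group,
because
\[
\phi_{g-1}-t_{g-1}s\le P_{g-1}'\qquad\text{and}\qquad
\phi_{g+1}+t_{g+1}s\ge P_{g+1}.
\]
Each wall is either inherited or described by $O(1)$ numbers, as (C) requires.

It remains to add up the sizes. On a fine row, the walls of $g$ extend at most
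$2s(t_{g-1}+t_{g+1})$ in total beyond the interval $[P_{g-1},P_{g+1}']$. Here a
missing neighbor is replaced by the old wall and contributes no extension.
Intervals whose indices differ by at least three have disjoint interiors. There
are at most $\tau$ thick groups, so their widths on this row sum to at most three
times the old width plus $(4s+1)\tau$. Their prices sum to at most the old prices
plus $2\tau$. By~\eqref{eq:price}, the thick slabs have total size at most
$3\mu+11\tau\le25\mu$.

The total for all groups is thus at most $26\mu+3\nu$. We compute the individual
sizes by evaluating the new walls, in $\Oh(s(\mu+p))=\Oh(s\mu)$ units.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tile}]
Let $\beta=1$ if $H\le s^2$ and $\beta=s$ otherwise. Prepend a path of weight zero
to make the height a multiple of $\beta s$. Take whole layers as gates and, in
the coarse case, the sides of the graph as walls. The corridor has
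$O(H/(\beta s))$ slabs, and no more than $5s$. Each has size $O(W/s)$. By
Lemmas~\ref{lem:fine}, \ref{lem:sweep} and~\ref{lem:coarse}, it can be swept in
$\Oh(HW/s^2)$ units and $\Oh(s)$ words. No step writes to large-memory.
\end{proof}

\section{Longest Common Subsequence and Edit Distance}

Write $\eta(x)$ for a factor of the form
$2^{O((\log x)^{2/3}(\log\log x)^{1/3})}=x^{o(1)}$. Our main result is the
following.

\begin{theorem}
\label{thm:main}
Let $n\ge m\ge M$. The edit distance and the LCS length of strings of lengths
$m$ and $n$ can be computed deterministically with $\eta(M)\,mn$ operations in
small-memory, $\eta(M)\,mn/M$ reads, and $\eta(M)\,mn/M^3$ writes. Hence, for
every $\omega$,
\[
Q(m,n)\le\eta(M)\Bigl(\frac{mn}{M}+\frac{\omega mn}{M^3}\Bigr)
\qquad\text{and}\qquad
T(m,n)\le\eta(M)\Bigl(mn+\frac{\omega mn}{M^3}\Bigr).
\]
\end{theorem}

\begin{proof}
If $M$ is bounded by a constant, use the ordinary dynamic program. Otherwise take
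the largest $s$ for which the $\Oh(s)$ words of Theorem~\ref{thm:tile} fit in
small-memory. Then $M/\eta(M)\le s\le M$. Let $K=s^3$.

We write to large-memory the distances on the layers $K,2K,\dots$ that precede
layer $m+n$ of the alignment graph. This takes $O(mn/K)$ writes. These layers
divide the graph into strips, which we process in order.

Cover the last layer of a strip by $O(1+m/K)$ intervals of at most $K$ vertices,
each beginning and ending at a grid node. Let $i_1$ and $j_1$ be the largest
coordinates in one interval. The vertices of the strip that can reach the
interval are those with $i\le i_1$ and $j\le j_1$. They form a layered graph, the
\emph{tile} of the interval, of width at most $\min(3K,2m+1)$.

Suppose that the first layer of the tile has $w$ vertices. Their distances are
already known. To supply them, attach a tree above the tile. It has a root
followed by layers of $1,2,\dots,w$ vertices, the last of which is the first layer
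of the tile. Every vertex above the tile has a child at its own position, and
in each such layer after the root the rightmost vertex has a second child to its
right. Each edge into the tile carries the known distance of its head, and the
other tree edges have weight zero. A window still needs only $O(s)$ reads, and
the total height is at most $4K$. So Theorem~\ref{thm:tile} lists the required
distances, with $H=O(\min(K,n))$ and $W=O(\min(K,m))$.

There are $\lceil(m+n)/K\rceil$ strips, each with $O(1+m/K)$ tiles. The products
$HW$ therefore sum to $O(mn)$. The total is $\Oh(mn/s^2)$ units, that is,
$\Oh(mn)$ operations and $\Oh(mn/s)$ reads.
\end{proof}

The proof uses the strings only to evaluate edge weights. It thus applies
equally to edit distance with character-dependent integer costs of $O(\log n)$
bits that can be evaluated in constant time. Applying Theorem~\ref{thm:tile} to
the whole alignment graph, with $s=\lceil n^{1/3}\rceil$, gives a bound for the
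ordinary RAM.

\begin{corollary}
\label{cor:space}
The edit distance and the LCS length of two read-only strings of length at most
$n$ can be computed deterministically in $n^2\,\eta(n)$ time and
$n^{1/3}\,\eta(n)$ space.
\end{corollary}

\myparagraph{What remains open}
For ED and LCS the algorithm uses only equality tests on characters. By
Theorem~\ref{thm:lower}, within that class and up to the factor $\eta(M)$, its
cost is optimal for $\omega\le M^2$ and its time is optimal for $\omega\le M^3$. We
do not prove optimality for larger $\omega$, and we gain nothing when $M$ is
constant. Because of the factor $\eta(M)$, the bounds of~\cite{BFGGS} can also be
smaller than ours where they are already within $M^{o(1)}$ of optimal.

The strongest statement one could hope for in this direction is
Corollary~\ref{cor:space} with $n^{o(1)}$ space, and we neither prove nor refute
it. Our exponent comes from~\eqref{eq:price}. Choosing the closest of $s$ pairs of
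paths pays for recomputing a boundary over $s^2$ layers, and small-memory holds
about $s$ such descriptions.

\end{document}
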